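# The entropies of real polynomial dynamical systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the topological entropies of polynomial self-maps of cubes with rational coefficients are exactly the nonnegative right-computable real numbers. The same holds for quadratic maps and for polynomial differential equations. In every sufficiently large fixed dimension, no algorithm approximates the entropy of such a system. This answers Milnor's question "Is entropy effectively computable?" negatively for polynomial maps and flows.

## 1. Introduction

Milnor [M] asked whether the topological entropy $h$ of an explicitly given dynamical system can be computed to within a given error. Gangloff, Herrera, Rojas and Sablik [GHRS, Problem 1] asked for the exact position of the entropies of a class of systems in the arithmetical hierarchy.

A real number is *right-computable* if it is the infimum of a computable sequence of rationals. Such a number need not be computable.

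**Previous results.**

- Entropy can be computed for piecewise monotone interval maps from the ordering of their critical orbits [MT].
- It cannot be computed for cellular automata (Hurd, Kari and Culik [HKC]), or for piecewise affine maps in dimension four (Koiran [Ko]).
- The entropies of $\mathbb Z^2$ shifts of finite type are the nonnegative right-computable numbers (Hochman and Meyerovitch [HM]).
- The entropy of a computable map is a $\Sigma_2$ real, and this bound is sharp on the Cantor set [GHRS].

For smooth maps, Misiurewicz's discontinuity examples (see [M]) exclude algorithms that see only approximations to the map. They do not apply when exact rational coefficients are given. Polynomial flows can simulate Turing machines [CMP], and their global asymptotic stability is undecidable [SLL], but these results do not concern entropy. To my knowledge, both problems above were open for polynomial maps and flows.

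**New results.** Let $I=[0,1]$. All polynomials defining our systems have rational coefficients. Consider three classes:

- $\mathcal P_d$, the polynomial maps $I^d\to I^d$;
- $\mathcal Q_d\subset\mathcal P_d$, the maps of degree at most two;
- $\mathcal V_d$, the time-one maps of polynomial vector fields for which $I^d$ is forward invariant.

An element of $\mathcal V_d$ is specified by its vector field. It is a real-analytic diffeomorphism of the cube onto its image.

There is an integer $d_0$ such that the following hold for all $d\ge d_0$.

**Theorem A.** *For each of the classes $\mathcal P_d$, $\mathcal V_d$ and $\bigcup_n\mathcal Q_n$, the set of topological entropies is exactly the set of nonnegative right-computable numbers.*

**Theorem B.** *For each of $\mathcal Q_d$ and $\mathcal V_d$, there are a constant $h_0>0$ and an algorithm that converts a Turing machine into a system in that class. Its entropy is $0$ if the machine halts and $h_0$ otherwise. Hence no algorithm approximates entropy to within $h_0/3$. Moreover, deciding whether the entropy is positive is $\Sigma^0_2$-complete.*

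In particular, some quadratic map with rational coefficients has noncomputable entropy. Our $d_0$ is large, and we claim nothing about low-dimensional families such as Hénon maps.

**Method.** Yoshinaga [Yo] constrained the Kontsevich–Zagier periods by bounding their computational complexity. He counts grid cubes using Tarski's theorem and controls the error using a parametrization theorem for semialgebraic sets. Section 3 applies this scheme to entropy.

Sections 4–7 show that the resulting constraint is the only one. Thus every nonnegative period is an entropy, and so is Yoshinaga's non-period. As in [HM], the system carries a parameter $t$, produces entropy at a rate increasing in $t$, and shuts down if $t$ is too large. The difficulty is to make the shutdown affect every invariant measure of positive entropy without using cutoff functions.

## 2. Tools and reduction

A *box* is a product of compact intervals with rational endpoints. Self-maps of boxes are conjugate to self-maps of cubes by rational affine maps. Invariant measures are probability measures. We write $\mathbb T$ for the unit circle and $\lambda$ for Haar measure on any torus. Real vectors carry the maximum norm.

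### Entropy of skew products

Let $F$ be a continuous skew product over $T:X\to X$, with compact metric base and fibre. Let $h_b$ be the entropy of $F$ on the fibre over $b$. Bowen [Bo] proved that $h(F)\le h(T)+\sup_b h_b$. If $h(T)=0$, the relative variational principle [LW] gives
$$h(F)=\sup_{\nu\text{ ergodic for }T}\int h_b\,d\nu(b).\tag{1}$$
Since $h_b\le h_{Tb}$, the function $h_b$ is almost everywhere constant for each ergodic $\nu$.

Let $S=[-2,2]^2\subset\mathbb C$, and put
$$m(z)=|z-1|^2/13,\qquad N(z)=z(8-|z|^2)/7 .$$
Then $m(S)\subset I$ and $m(\mathbb T)=[0,4/13]$.

A *rotor* is a coordinate $z\in S$ evolving by $z'=\omega N(z)$, where $1\le|\omega|\le6/5$ and $\omega$ may depend on other coordinates. The function $r(8-r^2)/7$ lies in $[0,5/4)$ on $[0,\sqrt8]$ and increases on $[0,3/2]$. It exceeds $r$ on $(0,1)$ and is less than $r$ for $r>1$. So $|z'|<3/2$. By recurrence, an ergodic measure has either $z=0$ or $1\le|z|\le3/2$ almost everywhere. If $|\omega|\equiv1$, the second alternative is $|z|=1$.

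**Lemma 1.** *A skew product has the same entropy as its base if its fibre maps are all of one of these types: nondecreasing interval maps; orientation-preserving circle homeomorphisms; $1$-Lipschitz maps; rotor maps.*

*Proof.* By Bowen's inequality, it suffices to show that $(n,\varepsilon)$-separated subsets of a fibre have $O_\varepsilon(n)$ points. In the first two cases, only $O(1/\varepsilon)$ adjacent pairs are separated at any one time. The third case is clear. For a rotor, after one step the radii move monotonically and the arguments move rigidly. ∎

### Diophantine encoding

For a computably enumerable (c.e.) set $W\subset\mathbb Q\cap I$, put $t_W=\inf(W\cup\{1\})$.

We use the Davis–Putnam–Robinson–Matiyasevich theorem in its universal form [Ma]. From an index for $W$, it produces $P\in\mathbb Z[n_1,\dots,n_k]$ such that, for $n_1,n_2\in\mathbb N=\{0,1,\dots\}$,
$$\frac{n_1}{n_2+1}\in W\iff\exists\, n_3,\dots,n_k\in\mathbb N:\ P(n)=0 .$$
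The number $k$ and a bound on $\deg P$ are independent of $W$. Set
$$R(n,t)=(n_2+1)\bigl(P(n)^2-t\bigr)+n_1 .$$
Its degree in $n$ is at most an absolute constant $D$. For $t\in I$,
$$t\le t_W\ \Rightarrow\ R(\cdot,t)\ge0\text{ on }\mathbb N^k,\qquad t>t_W\ \Rightarrow\ \inf_{\mathbb N^k}R(\cdot,t)=-\infty.\tag{2}$$
Indeed, $R\ge0$ where $P\ne0$, and $R=n_1-(n_2+1)t$ where $P=0$. The fraction $n_1/(n_2+1)$ need not be reduced, which gives the value $-\infty$.

### Reduction to two propositions

**Proposition 2.** *Given $F\in\mathcal P_d\cup\mathcal V_d$, one can enumerate rationals whose infimum is $h(F)$.*

**Proposition 3.** *For quadratic maps, and also for flows, there are a dimension $d$ and a computable, continuous, strictly increasing function $H:I\to\mathbb R$ with $H(0)=0$ and the following property. From an index for $W$ one can compute a system $F_W$ on $I^d$ with $h(F_W)=H(t_W)$.*

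*Proof of Theorems A and B.* Adding constant coordinates raises the dimension without changing entropy. Proposition 2 shows that all entropies are right-computable.

Conversely, let $h\in[0,H(1)]$ be right-computable. Then $W=\{t\in\mathbb Q\cap I:H(t)>h\}$ is c.e., and $H(t_W)=h$. For larger $h$, realize $h/n$. Then take the $n$-th iterate in $\mathcal P_d$, multiply the vector field by $n$ in $\mathcal V_d$, or take the product of $n$ copies in the quadratic case.

For Theorem B, let $W=\{0\}$ if the machine halts and $W=\emptyset$ otherwise, and put $h_0=H(1)$. Positivity is a $\Sigma_2^0$ property by Proposition 2. For a c.e. set $E\subset\mathbb N$, the set $W=\{1/(j+1):j\in E\}$ has $t_W>0$ exactly when $E$ is finite. Finiteness of c.e. sets is $\Sigma^0_2$-complete. ∎

## 3. The upper bound: proof of Proposition 2

Let $\|\varphi\|_r$ be the supremum of the absolute values of the partial derivatives of $\varphi$ of orders $1,\dots,r$. We use the Yomdin–Gromov lemma [Bu, PW], applied to the graph of a polynomial map.

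> For all $r,d$ there is an integer $C_0$ with the following property. For every real polynomial map $P:\mathbb R^d\to\mathbb R^d$ of degree less than $r$, the set $Y=(0,1)^d\cap P^{-1}([-1,2]^d)$ is covered by at most $C_0$ semialgebraic $C^r$ maps $\psi:(0,1)^d\to Y$ with $\|\psi\|_r,\|P\psi\|_r\le1$. The graph of each $\psi$ is defined by at most $C_0$ polynomials of degree at most $C_0$.

For fixed $r,d,C_0$, this property is a first-order sentence over the real field. By Tarski's theorem, a valid $C_0$ can be found by search. All constants $C,C_i$ below are computable from $r$ and $d$.

Let $L\ge1$ be an integer Lipschitz constant for $F$ on $I^d$. Fix integers $r\ge2$ and $q\ge1$, and put $G=F^q$ and $\Lambda=2L^q$. Divide $I^d$ into closed cubes $Q$ of side $1/M$, with homotheties $\iota_Q:I^d\to Q$. Rescaling multiplies derivatives of order $j$ by $M^{1-j}$. So we can compute $M$ such that
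$$\|\iota_{Q'}^{-1}G\iota_Q\|_r\le\Lambda\quad\text{on }[-2,3]^d\quad\text{for all }Q,Q'.$$
For flows, the necessary derivative bounds near the cube come from the variational equations and Gronwall's inequality.

Let $A_n$ be the number of words $Q_0\dots Q_{n-1}$ for which some $x$ satisfies $G^jx\in Q_j$ for all $j<n$. For polynomial maps, $A_n$ is computable by Tarski's theorem. For flows, it is computable from above: by compactness, numerical integration eventually certifies each impossible word. The sequence is submultiplicative, so
$$\hat h=\lim_n n^{-1}\log A_n=\inf_n n^{-1}\log A_n$$
is right-computable, uniformly in the data. We claim that
$$\hat h-d\log2\le h(G)\le\hat h+\log(C\Lambda^{d/r}).\tag{3}$$

The left inequality holds because a set of diameter less than $1/M$ meets at most $2^d$ grid cubes.

For the right inequality we follow Yomdin [Y]. Fix a word $Q_0\dots Q_n$ and put $G_j=\iota_{Q_j}^{-1}G^j\iota_{Q_0}$. We show by induction that
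$$\{w:G_jw\in I^d\text{ for }0\le j\le n\}$$
is covered by at most $3^d(C\Lambda^{d/r})^n$ maps $\varphi:(0,1)^d\to\mathbb R^d$ such that, for all $j\le n$, the map $G_j\varphi$ takes values in $[-2,3]^d$ and $\|G_j\varphi\|_r\le1$. Translations suffice for $n=0$.

Given such a $\varphi$, the chain rule gives $\|G_{n+1}\varphi\|_r\le C_1\Lambda$. Cover its domain by at most $C_3\Lambda^{d/r}$ open subcubes of side at most $(C_2\Lambda)^{-1/r}$, and rescale each to $(0,1)^d$. For suitable $C_2$, the rescaled map $G_{n+1}\varphi$ differs from its Taylor polynomial $P$ of degree $r-1$ by at most $1$ in all derivatives of orders $0,\dots,r$.

The corresponding set $Y$ contains all points sent into $I^d$, and is itself sent into $[-2,3]^d$. For the maps $\psi$ of the lemma, $\|G_j\varphi\psi\|_r\le C_4$ for all $j\le n+1$. A bounded further subdivision restores the bound $1$. This completes the induction.

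The image of each $\varphi$ contains $O(\varepsilon^{-d})$ points of an $(n+1,\varepsilon)$-separated set, uniformly in $n$. This proves (3).

By (3), the number $q^{-1}\bigl(\hat h+\log(C\Lambda^{d/r})\bigr)$ is at least $h(F)$, and exceeds it by at most $O_{r,d}(1/q)+(d/r)\log L$. Its infimum over $r$ and $q$ is therefore $h(F)$. ∎

## 4. A horseshoe driven by a clock

The next lemma produces exactly $\log2$ of entropy per revolution of a clock $\zeta$, however irregularly the clock runs.

**Lemma 4.** *There are a rational $\delta\in(0,1/2]$ and polynomials $g:I\to(0,1)$ and $a:S\to(0,1/\delta)$, with rational coefficients, for which the following holds.*

*Let $T$ be a continuous self-map of a compact metric space $X$. Let $s:X\to[0,\delta]$, $y:X\to I$ and $\zeta:X\to S$ be continuous, with $\zeta\circ T=(1+\mathrm is)N(\zeta)$. Put*
$$\gamma=y|\zeta|^2/8,\qquad\alpha=\gamma s\,a(\zeta),\qquad\beta=\gamma s\,a(-\zeta),$$
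*and extend $T$ to $X\times I^2$ by*
$$u'=u+\beta(v-u),\qquad v'=v+\alpha(g(u)-v).\tag{4}$$
*Let $\nu$ be ergodic for $T$. If $\gamma s=0$ almost everywhere, then $h_b=0$ almost everywhere. If $y\ge1/8$ and $|\zeta|\ge1$ almost everywhere, then almost everywhere*
$$h_b=\frac{\log2}{2\pi}\int\arctan s\,d\nu .$$

*The same holds in continuous time, with $s$ in place of $\arctan s$, for*
$$\dot\zeta=(\mathrm is+1-|\zeta|^2)\zeta,\qquad\dot u=\beta(v-u),\qquad\dot v=\alpha(g(u)-v).\tag{5}$$

*Proof.* Let $J_1=[0.2,0.4]$ and $J_2=[0.6,0.8]$. By $C^1$ approximation, choose a polynomial $g:I\to(0,1)$ such that:

- $g<0.1$ on $[0,0.2]\cup[0.8,1]$, and $g>0.9$ on $[0.4,0.6]$;
- $|g'|>4$ on $J_1\cup J_2$, and $|g'|<1/2$ on $[0,0.1]$.

For a large integer $K$, fixed below, choose $a$ with
$$0<a(\zeta)-K\max(\operatorname{Im}\zeta,0)<1/K\quad\text{on }S,$$
and put $\delta=1/(2K+1)$. Then $\alpha,\beta\in I$, so (4) preserves $I^2$.

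If $\gamma s=0$ almost everywhere, the fibre maps along almost every orbit are identities. So assume the second hypothesis and $\int s\,d\nu>0$. Along a typical orbit, the lifted argument $\theta_n$ of $\zeta$ has increments $\arctan s_n\in[s_n/2,s_n]$, and $\theta_n/n\to\int\arctan s\,d\nu$.

*Half-turns.* Divide time into blocks $\{n:l\pi\le\theta_n<(l+1)\pi\}$. A complete block has $\sum s_n\le8$. Its times with $\theta_n-l\pi\in[\pi/6,5\pi/6]$ have $\sum s_n\ge1$. Since $\gamma\ge1/64$, a block with $l$ even satisfies
$$\sum\beta_n\le8/K,\qquad\sum\alpha_n\ge K/128.\tag{6}$$
For $l$ odd, $\alpha$ and $\beta$ are interchanged.

Let $\Gamma=\max_I|g'|$. In an even block, each step expands the tangent norm $\max(\Gamma|du|,|dv|)$ by at most $1+\Gamma\beta_n$. In an odd block, each step expands $\max(|du|,|dv|)$ by at most $1+\Gamma\alpha_n$. So all partial compositions within a block are uniformly Lipschitz.

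Start an even block with a unit tangent vector. By (6), $u$ and $du$ vary by $O(1/K)$ during the block. The final $v$ is a convex combination of the values $g(u_n)$ and of the initial $v$, which has weight at most $e^{-K/128}$. The final $dv$ is the same combination of the values $g'(u_n)du_n$ and the initial $dv$. Hence the block map is within $O(1/K)$ of $(u,v)\mapsto(u,g(u))$ in $C^1$.

In the same way, an odd block map is within $O(1/K)$ of $(u,v)\mapsto(v,v)$. So every full-turn map $\Phi=(\Phi^1,\Phi^2)$ satisfies
$$\Phi(u,v)=(g(u),g(u))+O(1/K)\quad\text{in }C^1,$$
with a constant depending only on $g$.

Put $V_i=J_i\times I$, $E_-=\{u\le0.1\}$ and $E_+=\{u\ge0.9\}$. Fix $K$ so large that every such $\Phi$ has the following properties.

1. On each $V_i$ we have $|\partial_u\Phi^1|\ge4$ and $|\partial_v\Phi^1|\le1/4$. The function $\Phi^2-\Phi^1$ is $1/4$-Lipschitz.
2. One vertical side of each $V_i$ maps into $E_-$ and the other into $E_+$.
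3. The complement of $V_1\cup V_2$ maps into $E_-\cup E_+$, which maps into $E_-$. On $E_-$, the map $\Phi$ is $1$-Lipschitz.

Since $h_b$ is almost everywhere constant, we may start at the beginning of a full turn.

*Lower bound.* A path from $E_-$ to $E_+$ has a subpath crossing each $V_i$. By property 2, the image of that subpath again joins $E_-$ and $E_+$. So all $2^n$ itineraries through the two strips occur over $n$ turns. They give $2^n$ orbits separated by $0.2$.

*Upper bound.* Suppose two orbits lie in the same strip at each of the turns $0,\dots,l-1$. Let $d_j$ be their distance at turn $j$, and $U_j$ the distance between their $u$-coordinates. For $0<j<l$, property 1 gives
$$4U_j\le d_{j+1}+d_j/4,\qquad d_j\le U_j+d_{j-1}/4 .$$
Therefore $d_j\le\frac9{16}\max_{i\le l}d_i$ for $0<j<l$, and so $\max_{i\le l}d_i=\max(d_0,d_l)$.

For an orbit, let $l\le n$ be the first turn at which it is outside the strips, with $l=n$ if there is none. Record $l$, the itinerary before $l$, and the $\varepsilon$-grid squares occupied at turns $0,l,l+1,l+2$. There are $O_\varepsilon(2^n)$ records. By the preceding paragraph and property 3, orbits with the same record are $\varepsilon$-close at all turns up to $n$. They are $O(\varepsilon)$-close between turns.

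So $h_b$ is $\log2$ times the number of turns per unit time, as claimed. In continuous time $|\zeta|=1$ and $\dot\theta=s$, and (6) holds with integrals. Gronwall's inequality gives the same tangent bounds, and variation of constants gives the same convex combinations. The rest of the proof is unchanged. ∎

## 5. A polynomial pulse generator

We need a zero-entropy system that sometimes emits an almost exact signal $1,0,0,\dots,0$. We use a pinched skew product, of the kind introduced in [GOPY] and analysed by Keller [Ke].

Let $\omega\in\mathbb Q(\mathrm i)\cap\mathbb T$ not be a root of unity. Choose a positive integer $q$ with $q\omega\in\mathbb Z[\mathrm i]$. Put $L=6000q^2$ and $f(x)=1-(1-x)^L$. On $\mathbb T\times I$, consider
$$z'=\omega z,\qquad x'=m(z)f(x).$$
Define $\xi^{(0)}=1$ and $\xi^{(n+1)}(\omega z)=m(z)f(\xi^{(n)}(z))$. These functions decrease to a function $\xi$ whose graph is invariant.

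**Lemma 5.**

1. *For every $\varepsilon>0$, the set $\{z:|z-1|<\varepsilon,\ \xi(z)\ge1/L\}$ has positive measure.*
2. *For every ergodic measure, either $x=0$ almost everywhere or $x=\xi(z)>0$ almost everywhere.*
3. *The convergence $\xi^{(n)}\to\xi$ in $L^1(\lambda)$ has a computable rate.*

*Proof.* (1) We have $f(x)\ge\frac12\min(Lx,1)$. Induction gives
$$\xi(z)\ge\inf_{n\ge1}\ \tfrac12(L/2)^{n-1}\prod_{j=1}^nm(\omega^{-j}z).\tag{7}$$

To bound the product, we start with a device of Hardy and Littlewood [HL]. Put $b_n=\prod_{j=1}^n(1-\omega^j)^{-1}$. Euler's formal identity
$$\sum_{n\ge0} b_nX^n=\exp\sum_{j\ge1}\frac{X^j}{j(1-\omega^j)}$$
gives $nb_n=\sum_{j=1}^nb_{n-j}/(1-\omega^j)$. Since $q^j(1-\omega^j)$ is a nonzero Gaussian integer, $|1-\omega^j|\ge q^{-j}$. By induction, $|b_n|\le q^n$.

Take $\varepsilon<1$ and put $G(z)=\log^+(\varepsilon/|z-1|)$. For $r\le1$, the arc $\{|z-1|<r\}$ has measure between $r/\pi$ and $r/2$. Hence $\int G\,d\lambda\le\varepsilon/2$. By the maximal ergodic inequality,
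$$\sum_{j=1}^nG(\omega^{-j}z)\le2n\quad\text{for all }n$$
outside a set of measure at most $\varepsilon/4$. As $\varepsilon/4<\varepsilon/\pi$, this holds on a positive-measure subset of $\{|z-1|<\varepsilon\}$. For $z$ in that subset,
$$|1-\omega^j|\le2\max(|z-\omega^j|,\varepsilon)=2|z-\omega^j|\,e^{G(\omega^{-j}z)} .$$
Consequently
$$\prod_{j=1}^nm(\omega^{-j}z)\ge(52e^4q^2)^{-n}\ge(L/2)^{-n},$$
and (7) gives $\xi(z)\ge1/L$.

(2) The set $\{\xi>0\}$ is invariant modulo a null set, so by (1) it has full measure. Every invariant measure $\mu$ projects to $\lambda$ and satisfies $x\le\xi(z)$ almost everywhere. An ergodic measure gives $\{x=0\}$ mass $0$ or $1$.

Suppose $x>0$ almost everywhere. Put
$$\phi(x)=\log\frac{f(x)}x=\log\sum_{j=0}^{L-1}(1-x)^j .$$
Then $\phi'\le-1/L$ on $I$. The coboundary $\log x'-\log x=\log m(z)+\phi(x)$ is integrable, so its integral vanishes. Therefore $\int\phi(x)\,d\mu=\log13$. This also holds for the invariant measure on the graph of $\xi$. Since $\phi$ is strictly decreasing, $x=\xi(z)$ almost everywhere.

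(3) The same identity gives
$$\|\xi^{(n)}-\xi\|_1\le L\Bigl(\log13-\int\phi(\xi^{(n)})\,d\lambda\Bigr).$$
The right side is computable and tends to zero. ∎

Let $\Psi$ be an iterate of $x\mapsto4x(1-x)$ that takes the value $1$ somewhere in $(0,4/(13L))$. Add a second rotating coordinate $w\in\mathbb T$, and define the *pulse*
$$p=\Psi(x\,m(w))\in I .$$

**Lemma 6.** *For all $n$ and $\eta>0$, there is a positive-measure set of $(z,w)\in\mathbb T^2$ such that the orbit starting with $x=\xi(z)$ has $p(0)>1-\eta$ and $p(1),\dots,p(n)<\eta$.*

*Proof.* Take $z$ in the set of Lemma 5(1). Since $x(0)\ge1/L$, a nonempty open set of $w$ gives $p(0)>1-\eta$. For $1\le j\le n$ we have $x(j)\le L^n\varepsilon^2$. Since $\Psi(0)=0$, small $\varepsilon$ gives $p(j)<\eta$ for every $w$. Apply Fubini's theorem. ∎

## 6. Proof of Proposition 3 for maps

### The map

Choose multiplicatively independent numbers $\omega_i,\tilde\omega_i\in\mathbb Q(\mathrm i)\cap\mathbb T$ for $0\le i\le k$. For example, take $\varpi/\bar\varpi$ for Gaussian primes $\varpi$ over distinct primes congruent to $1$ modulo $4$. Use a common denominator $q$ in Section 5, and let $\xi_i$ be the function associated with $\omega_i$. None of these choices depends on $W$.

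On $I^{D+1}$, define $(Ac)_j=(c_j+c_{j-1})/2$ for $0\le j\le D$, with $c_{-1}=0$. For $\mathbf e=(1,0,\dots,0)$ we have $(A^n\mathbf e)_j=2^{-n}\binom nj$.

Expand $R$ in products of binomial coefficients. This gives a polynomial $\ell(t,c_1,\dots,c_k)$, affine in $t$ and linear in each vector $c_i\in I^{D+1}$, with
$$\ell(t,A^{n_1}\mathbf e,\dots,A^{n_k}\mathbf e)=\kappa\,2^{-\sum n_i}R(n,t).\tag{8}$$
We choose the rational $\kappa>0$ so small that $|\ell|\le1$.

The base map $T$ acts on the coordinates $t,x_i,y\in I$, $\ z_i,w_i,\zeta\in S$, $\ c_i\in I^{D+1}$ and $\sigma\in[-1,1]$. Put
$$p_i=\Psi(x_im(w_i)),\qquad s=\delta t\prod_{i=0}^k\frac{x_i|z_i|^2|w_i|^2}{64},$$
and define
$$
\begin{aligned}
t'&=t,\\
z_i'&=\omega_iN(z_i),\quad w_i'=\tilde\omega_iN(w_i),\quad x_i'=m(z_i)f(x_i)&&(0\le i\le k),\\
c_i'&=(1-p_i)Ac_i+p_i\mathbf e&&(1\le i\le k),\\
\sigma'&=(1-p_0)\sigma+p_0\,\ell(t,c_1,\dots,c_k),\\
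y'&=y+y\bigl(\sigma-(4y-2)^2\bigr)/32,\\
\zeta'&=(1+\mathrm is)N(\zeta).
\end{aligned}
$$
Let $F$ be the extension of $T$ by (4). The vector $c_i$ counts the time since the last pulse $p_i$. The coordinate $\sigma$ samples and holds a multiple of $R$, and $y$ is an irreversible switch.

The rule for $y$ has derivative at least $11/32$ in $y$, fixes $0$, and sends $1$ below $1$. It also satisfies
$$y'\le(1+\sigma/32)y,\qquad y\le\tfrac18\Rightarrow y'\le\tfrac{31}{32}y,\qquad \bigl(\sigma\ge0,\ y\ge\tfrac12\bigr)\Rightarrow y'\ge\tfrac12.\tag{9}$$
So $F$ preserves a box whose dimension is independent of $W$. Applying Lemma 1 to the coordinates in the order listed gives $h(T)=0$.

### Its entropy

Let $\nu$ be ergodic for $T$. Then $t$ is almost everywhere constant. By (9), either $y=0$ or $y>1/8$ almost everywhere.

Call $\nu$ *active* if none of $z_i,w_i,x_i,y,\zeta$ vanishes almost everywhere. By Lemma 4, the other measures contribute zero to (1).

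Suppose $\nu$ is active. By unique ergodicity, the $z_i$ and $w_i$ are independent and uniform on $\mathbb T$. By Lemma 5, $x_i=\xi_i(z_i)$. By Lemma 4, the contribution of $\nu$ to (1) is
$$H(t)=\frac{\log2}{2\pi}\int_{\mathbb T^{k+1}}\arctan\Bigl(\delta t\prod_{i=0}^k\frac{\xi_i(z_i)}{64}\Bigr)d\lambda .$$
This function is continuous, strictly increasing, zero at $0$, and independent of $W$. It is computable by Lemma 5(3). The next lemma therefore gives $h(F)=H(t_W)$.

**Lemma 7.** *An active measure with parameter $t$ exists if and only if $t\le t_W$.*

*Proof.* Let $t\le t_W$. Start with the $z_i,w_i$ distributed by Haar measure, and with $x_i=\xi_i(z_i)$, $c_i=\mathbf e$, $\sigma=0$, $y=1/2$ and $\zeta=1$. Each $c_i$ remains a nonnegative combination of the vectors $A^n\mathbf e$. By (2) and (8), $\ell\ge0$ at all times. Hence $\sigma\ge0$ and $y\ge1/2$ at all times. Also $|\zeta|\ge1$.

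A weak limit of the time averages of this distribution is invariant and retains these closed conditions. It has the same ergodic marginal on the coordinates $(z_i,w_i,x_i)$. Almost every ergodic component of it is active.

Now let $t>t_W$, and suppose $\nu$ is active. Choose $n\in\mathbb N^k$ for which (8) has a negative value $-\sigma_0$. Choose $M$ with $(1-\sigma_0/32)^M<1/16$, and put $\tau=1+\max n_i$. Consider the following ideal pulses.

- For $1\le i\le k$, the pulse $p_i$ equals $1$ at time $\tau-n_i-1$ and $0$ at the next $n_i$ times.
- The pulse $p_0$ equals $1$ at time $\tau$ and $0$ at the next $M$ times.

They force $c_i(\tau)=A^{n_i}\mathbf e$, and then $\sigma=-\sigma_0$ at times $\tau+1,\dots,\tau+M$. By (9), $y(\tau+M+1)<1/16$. This holds for all initial values of $c_i,\sigma,y$ and all values of the unspecified pulses.

By uniform continuity, there is $\eta>0$ such that $y(\tau+M+1)<1/8$ whenever the specified pulses are within $\eta$ of their ideal values. Under $\nu$, the $k+1$ pulse sequences are stationary and independent. By Lemma 6, this event has positive measure. That contradicts $y>1/8$ almost everywhere. ∎

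### Reduction to degree two

Call a map between boxes *layered* if it is a composition of polynomial maps of degree at most two between boxes. Layered maps are closed under composition and under forming tuples, because inputs can be copied and carried along.

Suppose the tensor Bernstein coefficients of a polynomial map, in some degree, lie in its target box. Then the map is layered, since de Casteljau's algorithm evaluates it by repeated convex combinations $(x,b,b')\mapsto(1-x)b+xb'$. This covers the following maps.

- Any polynomial map into the interior of a box. Under degree elevation, its Bernstein coefficients approach its values on the corresponding grid uniformly. Examples are $g$, $\delta a$ and the rotor rules.
- The polynomial $\ell$. It is affine in each scalar variable, so its Bernstein coefficients are its vertex values.
- The rule for $y$. Its cubic Bernstein coefficients in $y$ are $0$, $(28+\sigma)/96$, $(72+2\sigma)/96$ and $(28+\sigma)/32$.

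All remaining operations in $F$ are built from affine maps, $m$, $|z|^2/8$, $4x(1-x)$, products in $I$, and convex combinations. Hence $F=G_n\circ\dots\circ G_1$ for maps $G_j:X_{j-1}\to X_j$ of degree at most two between boxes, with $X_n=X_0$. The number $n$ and the dimensions do not depend on $W$.

On $X_0\times\dots\times X_{n-1}$, put
$$F_W(b_0,\dots,b_{n-1})=(G_nb_{n-1},G_1b_0,\dots,G_{n-1}b_{n-2}).$$
This map has degree at most two. Its $n$-th iterate is the product of the $n$ cyclic rearrangements of $G_n\circ\dots\circ G_1$. Each has entropy $h(F)$, by the standard identity $h(G\circ G')=h(G'\circ G)$. So $h(F_W)=h(F)=H(t_W)$. ∎

## 7. Proof of Proposition 3 for flows

The pinching in Section 5 is not invertible. For flows we replace it by an irrational flow with stationary points, a Stepanoff flow [O]. The counters now take real values, so we first need a real form of (2).

### A real form of the encoding

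We follow Richardson [R] and, like Laczkovich [La], avoid using $\pi$ as a coefficient. For $x=(x_0,\dots,x_{k+1})\in[0,\infty)^{k+2}$, put
$$Q=x_0^D\Bigl(R\bigl(\tfrac{x_1}{x_0},\dots,\tfrac{x_k}{x_0},t\bigr)+1\Bigr),\qquad\Delta=\sum_{i=0}^k\sin^2x_i+(x_0-3-\sin x_{k+1})^2 .$$
The function $Q$ is a polynomial. Compute an integer $C\ge1$ such that $M(x)=C(1+\sum x_i^2)^D$ satisfies
$$|Q(x,t)|\le M(x),\qquad|Q(x,t)-Q(x',t)|\le\tfrac12M(x)\|x-x'\|$$
for $t\in I$ and $\|x-x'\|\le1$. Set $\tilde R=Q+4M^2\Delta$. We claim that
$$\tilde R(\cdot,t)\ge0\text{ on }[0,\infty)^{k+2}\iff t\le t_W.\tag{10}$$

Let $t\le t_W$. If $\Delta\ge1/4$, then $\tilde R\ge M^2-M\ge0$. Otherwise $(x_0,\dots,x_k)$ is within $\frac\pi2\sqrt\Delta$ of a point $\pi(n_0,\dots,n_k)$ with $n_i\in\mathbb N$. Also $1.5<x_0<4.5$, which forces $n_0=1$. At that point $Q\ge1$, so
$$\tilde R\ge1-M\sqrt\Delta+4M^2\Delta>0 .$$
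If $t>t_W$, choose $n$ with $R(n,t)<-1$. Then $\tilde R<0$ at $x^*=(\pi,\pi n,\arcsin(\pi-3))$. This proves (10).

Let $Z(x)$ be the vector of all monomials in $x_i,\cos x_i,\sin x_i$ up to a fixed degree, large enough to express $\tilde R$ for every $W$. Formal differentiation gives commuting integer matrices $D_i$ with $\partial_iZ=D_iZ$. Choose an integer $\Gamma\ge1+\max\|D_i\|$. Put $B_i=D_i-\Gamma\,\mathrm{Id}$ and $\mathbf e=Z(0)$. Then
$$\exp\Bigl(\sum x_iB_i\Bigr)Z(x')=e^{-\Gamma\sum x_i}Z(x+x').\tag{11}$$
Let $c$ range over the cube $\|c\|\le1$. Choose $\ell(t,c)$, affine in $t$ and linear in $c$, with $|\ell|\le1$ and $\ell(t,Z(x))=\kappa\tilde R(x,t)$ for some rational $\kappa>0$.

### The vector field

Let $J=k+6$, and let $q_1,\dots,q_J$ be distinct primes. Take coordinates $t,\Omega_j,y\in I$ and $z_j,w,\zeta\in S$ for $1\le j\le J$, together with $c$ and $(u,v)\in I^2$. Put
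$$\rho=\tfrac13\sum_{j=1}^3m(z_j),\qquad\mu=m(z_4),\qquad p_i=m(z_{i+5})\quad(0\le i\le k+1),$$
$$s=\delta t\rho\,\frac{|w|^2}8\prod_{j=1}^J\frac{|z_j|^2}8 .$$
The field consists of (5) and
$$
\begin{aligned}
\dot t&=0,\qquad\dot\Omega_j=1/q_j-\Omega_j^2,\qquad\dot z_j=(\mathrm i\Omega_j\rho+1-|z_j|^2)z_j,\\
\dot w&=\bigl(\mathrm i(\mu+m(w))+1-|w|^2\bigr)w,\\
\dot c&=\sum_ip_iB_ic+m(w)(\mathbf e-c),\\
\dot y&=y\bigl(\ell(t,c)-(4y-2)^2\bigr).
\end{aligned}
$$
On every face of the box it is tangent or points inward. For the coordinates in $S$, this holds because all angular speeds lie in $[0,2]$.

*The base has zero entropy.* The base consists of all coordinates except $u,v$. Every invariant measure is carried by the compact invariant set on which $\Omega_j=q_j^{-1/2}$ and all of $|z_j|,|w|,|\zeta|$ lie in $\{0,1\}$. There the $z$-flow consists of linear flows on tori, multiplied by $\rho$.

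Along a nonstationary orbit, the derivative of this flow multiplies the constant direction vector by $\rho(z(\tau))/\rho(z(0))$. It acts trivially on the quotient by that direction. By recurrence, all Lyapunov exponents vanish, so Ruelle's inequality gives zero entropy. Lemma 1 handles the remaining base coordinates.

*Active measures.* Call an ergodic base measure $\nu$ *active* if none of $z_j,w,\rho,y,\zeta$ vanishes almost everywhere. The other measures contribute zero to (1). Since $\dot y\le-y$ when $y\le1/8$, an active measure has $y>1/8$ almost everywhere.

Let $\nu_z$ be the marginal of an active measure on $\mathbb T^J$. Invariance gives $\int\rho\,\Omega\cdot\nabla\varphi\,d\nu_z=0$ for smooth $\varphi$. The $\Omega_j$ are linearly independent over $\mathbb Q$, so all nonconstant Fourier coefficients of $\rho\nu_z$ vanish. Hence
$$\nu_z=\frac{\rho^{-1}\lambda}{Z_0},\qquad Z_0=\int\rho^{-1}d\lambda .$$
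The number $Z_0$ is finite and computable, because $\rho$ has a single nondegenerate quadratic zero on $\mathbb T^3$. Conversely, this formula defines an invariant measure, which is ergodic by the uniqueness just shown. By Lemma 4, an active measure contributes
$$H(t)=\frac{\delta\log2}{2\pi\,8^{J+1}Z_0}\,t .$$
It remains to prove Lemma 7 for this flow.

*The case $t\le t_W$.* By (11) and variation of constants, the closed convex cone generated by the vectors $Z(x)$, $x\ge0$, is forward invariant for $c$. By (10), $\ell\ge0$ on this cone. Start with $\Omega_j=q_j^{-1/2}$, with $z$ distributed by $\nu_z$, and with $w=\zeta=1$, $c=\mathbf e$, $y=1/2$. Then $y\ge1/2$ at all times. Averaging as in Lemma 7 produces an active measure.

*The case $t>t_W$.* Put $B=\sum x_i^*B_i$. Then $\ell(t,e^B\mathbf e)<0$, and $\|e^{\tau B}\|\le e^{-\tau}$ for $\tau\ge0$.

First drive $(w,c,y)$ by the ideal constant controls $\mu=0$ and $p=\varepsilon x^*$ on the time interval $[-\varepsilon^{-2},2/\varepsilon]$, with $w(0)=-1$. The function $r=m(w)$ is the angular speed of a homoclinic orbit on $\mathbb T$, so $\int_{\mathbb R}r=2\pi$. For $\tau\in[1,2]$, variation of constants gives
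$$c(\tau/\varepsilon)=O(e^{-1/\varepsilon})+\int_{-\varepsilon^{-2}}^{\tau/\varepsilon}r(\tau')\exp\Bigl(-\int_{\tau'}^{\tau/\varepsilon}r\Bigr)e^{(\tau-\varepsilon\tau')B}\mathbf e\,d\tau' .$$
As $\varepsilon\to0$, dominated convergence shows that this tends to $(1-e^{-2\pi})e^{\tau B}\mathbf e$, uniformly in $\tau$ and in the initial value of $c$. So $\ell$ stays below a fixed negative constant for a time proportional to $1/\varepsilon$. For small $\varepsilon$, this forces $y(2/\varepsilon)<1/16$ for all initial values of $c$ and $y$.

Fix such an $\varepsilon$ with $\varepsilon\|x^*\|<4/13$. By Gronwall's inequality, there is $\eta\in(0,4/13)$ such that $y(2/\varepsilon)<1/8$ whenever $w(0)=-1$ and the controls remain within $\eta$ of their ideal values throughout the interval.

Now suppose an active measure exists. The conditions
$$\|p-\varepsilon x^*\|<\eta,\qquad\eta/2<\mu<\eta$$
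define a nonempty open subset of $\mathbb T^J$. They do not involve $z_1,z_2,z_3$, so this subset contains stationary points. Since $\nu_z$ has full support, the conditions hold for any prescribed length of time with positive probability.

While they hold, $w$ passes through $-1$ at least once in every time interval of length $4\pi/\eta$. So $y<1/8$ with positive probability, a contradiction.

By (1), the time-one map has entropy $H(t_W)$. This completes the proof of Proposition 3, and hence of Theorems A and B. ∎
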